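# Sharp lower bounds for nodal volume with Lipschitz and Hölder coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ solve a uniformly elliptic equation in divergence form in a ball of $\mathbb R^n$, $n\ge3$. Suppose that $u$ vanishes at the centre and has doubling index $N$. For Lipschitz coefficients we prove that the nodal volume is at least $cN$. For $C^\alpha$ coefficients with $\alpha>\frac{n-3}{n-1}$, where unique continuation may fail, we prove that it is at least $c(1+N)^\gamma$, with $\gamma=1-(n-2)\frac{1-\alpha}{1+\alpha}$. Examples show that the exponent and the threshold are both optimal. In particular, Nadirashvili's conjecture holds for $C^\alpha$ coefficients when $\alpha>\frac{n-3}{n-1}$ and fails when $\alpha<\frac{n-3}{n-1}$.

## 1. Introduction

Let $n\ge3$ and $B_r=B(0,r)\subset\mathbb R^n$. For a continuous real function $u$ on $B_2$ that is not identically zero on $B_{1/2}$, put
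$$
N=N(u)=\log_2\frac{\sup_{B_1}|u|}{\sup_{B_{1/2}}|u|},\qquad V=V(u)=\mathcal H^{n-1}(\{u=0\}\cap B_2).
$$

### Previous results

Suppose that $u$ is harmonic and $u(0)=0$.

- Logunov [L] proved Nadirashvili's conjecture $V\ge c$. He also proved it for smooth Riemannian metrics, and deduced the lower bound in Yau's conjecture.
- Logunov, Priya and Sartori [LPS] proved $V\ge c_\varepsilon N^{1-\varepsilon}$ and recorded the conjecture $V\ge cN$. They remarked that their method should extend to smooth metrics.
- Wang [W] proved $V\ge cN$ for Euclidean harmonic functions. This is the best previous result, and its order is attained by $\operatorname{Re}(x_1+ix_2)^N$. The proof uses holomorphic extension, and [W] asserts no result for variable coefficients.

For $C^\alpha$ coefficients with $\alpha<1$, unique continuation fails [P, Mi, Ma]. Upper bounds for nodal and critical sets are known in that setting under a doubling assumption [HJ, JW]. I know of no earlier lower bound there that does not deteriorate as the doubling index grows.

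### New results

We consider real weak solutions of
$$
\operatorname{div}(A\nabla u)+b\cdot\nabla u=0\quad\text{in }B_2,\tag{1.1}
$$
where $A$ is symmetric, $0<\alpha\le1$, and
$$
\Lambda^{-1}I\le A\le\Lambda I,\qquad |A(x)-A(y)|\le\Lambda|x-y|^\alpha,\qquad |b|\le\Lambda.\tag{1.2}
$$
Set
$$
\gamma=1-(n-2)\frac{1-\alpha}{1+\alpha}.
$$

**Theorem 1.** Let $\frac{n-3}{n-1}<\alpha\le1$. There are $c,C>0$, depending only on $n,\alpha,\Lambda$, such that every solution of (1.1) that is not identically zero on $B_{1/2}$ satisfies
$$
N^\gamma\le C(1+V).\tag{1.3}
$$
If also $u(0)=0$, then
$$
V\ge c(1+N)^\gamma.\tag{1.4}
$$
In particular, for Lipschitz $A$ and $u(0)=0$ we have $V\ge c(1+N)$.

**Theorem 2.** Let $0<\alpha<1$ and $\varepsilon>0$. There are smooth matrices $A_i$ satisfying (1.2) with a fixed $\Lambda$, and smooth solutions of $\operatorname{div}(A_i\nabla u_i)=0$ in $B_2$, such that
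$$
u_i(0)=0,\qquad N(u_i)\to\infty,\qquad V(u_i)\le N(u_i)^{\gamma+\varepsilon}.
$$
In particular, if $\alpha<\frac{n-3}{n-1}$, one can have $V(u_i)\to0$.

Thus the linear bound holds for all Lipschitz Riemannian metrics, and hence for all smooth ones. Wang's theorem is the case $A=I$, $b=0$. Lipschitz regularity is exactly what the linear bound requires in the Hölder scale. Theorem 1 also extends Logunov's lower bound in Yau's conjecture to rough metrics.

**Corollary 3.** Let $g$ be a $C^{0,\alpha}$ Riemannian metric on a closed $n$-manifold, with $\frac{n-3}{n-1}<\alpha\le1$. Every real Laplace eigenfunction $\varphi$ with large eigenvalue $\lambda$ satisfies $\mathcal H^{n-1}(\{\varphi=0\})\ge c_g\sqrt\lambda$. For $n=3$ this covers every Hölder metric.

The endpoint $\alpha=\frac{n-3}{n-1}$, $n\ge4$, is not settled here.

### Method

We introduce a scale $\rho(x)$ below which $u$ has bounded doubling, and we prove $\int 1/\rho\le C(1+V)$. This integral counts balls of two types.

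- In a ball of the first type, many lines meet the nodal set at two separated points. These balls are counted by $V$.
- In a ball of the second type, a regularisation of $\log^+|u|$ has two large consecutive increments on many lines. These balls are counted by a small multiple of $\int1/\rho$, which can be absorbed.

The nodal estimates of [L, LPS, W] are not used, but several ideas are borrowed. Counting scales by non-monotonicity along lines comes from Cheeger, Kleiner and Naor [CKN]. Working near maximum points on concentric spheres follows [L, LPS]. Lemma 5 adapts the subdivision method of Logunov and Malinnikova [LM]. The examples adapt the mode switching of Pliś, Miller and Mandache to a thin tube.

### Conventions

In Sections 2–5, $u$ is as in Theorem 1, and constants depend only on $n,\alpha,\Lambda$ unless indicated. We write $M(E)=\sup_E|u|$ and $M(x,r)=M(B(x,r))$. We use the weak and strong maximum principles and the interior $L^\infty$ and $C^{1,\alpha/2}$ estimates [GT, Chapter 8].

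Put $\beta=2\alpha/(1-\alpha)$. Then
$$
\gamma=1-\frac{n-2}{1+\beta},
$$
and the hypothesis of Theorem 1 says that $\beta>n-3$. For $\alpha=1$ we read $\beta=\infty$, $1/(1+\beta)=0$, and $r^{-\beta}=\infty$ for $r<1$.

## 2. Doubling estimates in a bounded range

We use the Carleman estimate of Escauriaza and Vessella [EV], in the form given in [NRT, Theorem 2.1]. Let $P=\operatorname{div}(\tilde A\nabla\,\cdot)$, where $\tilde A$ is symmetric, uniformly elliptic and Lipschitz on $B_1$. There are a constant $a_1\ge1$ and an explicit weight $w$, with $|x|/a_1\le w\le a_1|x|$ and $|\nabla w|\le a_1$, such that
$$
\int \tau w^{1-2\tau}|\nabla v|^2+\tau^3w^{-1-2\tau}v^2\le a_1\int w^{2-2\tau}|Pv|^2\tag{2.1}
$$
for all $\tau\ge a_1$ and all $v\in H^2$ compactly supported in $B_1\setminus\{0\}$. The constant $a_1$ depends only on $n$ and on the ellipticity and Lipschitz constants.

The next lemma says that, at scale $r$, the usual doubling estimate survives for doubling indices up to about $r^{-\beta}$. Its proof uses two known devices: smoothing the coefficients (compare [J]) and allowing divergence terms in a Carleman estimate (compare [IP]).

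**Lemma 4.** There is $a_0\ge8$ with the following property. For each $\kappa\in(0,1)$ there is $D_\kappa$ such that, if $\overline{B(x,r)}\subset B_2$, $r<1$, and
$$
D_\kappa\le H\le r^{-\beta}/D_\kappa,\qquad M(x,r)\le e^HM(x,r/a_0),
$$
then $M(x,2t)\le a_0^HM(x,t)$ for $\kappa r\le t\le r/a_0$.

*Proof.* Rescale $B(x,r)$ to $B_1$ and write $M(t)=M(0,t)$. The Hölder seminorm of $A$ is now at most $\Lambda r^\alpha$.

If $\alpha<1$, extend $A$ by composing with the nearest-point projection onto $\overline B_1$, and mollify at scale $\epsilon=r^{\beta/2}$. Since $r^\alpha=\epsilon^{1-\alpha}$, the resulting matrix satisfies
$$
|\nabla\tilde A|\le C,\qquad |A-\tilde A|\le C\epsilon.
$$
If $\alpha=1$, take $\tilde A=A$ and $\epsilon=0$.

Let $\Omega=\{\kappa/8<|x|<1\}$ and $\Omega'=\{\kappa/4\le|x|\le3/4\}$. Write $\|f\|=\|w^{-\tau}f\|_{L^2(\Omega)}$. Suppose that $v\in H^1$ and $f,G\in L^2$ are supported in $\Omega'$, and that $Pv=f+\operatorname{div}G$. We claim that
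$$
\tau^{3/2}\|v\|+\tau^{1/2}\|\nabla v\|\le C_\kappa(\|f\|+\tau\|G\|),\qquad\tau\ge a_1.\tag{2.2}
$$
Solve $Pz-\mu\tau^2z=\operatorname{div}G$ in $H_0^1(\Omega)$ and test with $w^{-2\tau}z$. Since $|\nabla\log w|\le C_\kappa$ on $\Omega$, a large enough $\mu=\mu_\kappa$ gives
$$
\|\nabla z\|+\tau\|z\|\le C_\kappa\|G\|.
$$
Take $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $\Omega'$. Then
$$
P(v-\chi z)=f-\mu\tau^2\chi z-[P,\chi]z.
$$
The right side has norm at most $\|f\|+C_\kappa\tau\|G\|$. In particular $v-\chi z\in H^2$, and (2.1) applied to this function gives (2.2).

Now let $\kappa\le t\le1/8$. Take a cutoff $\psi$ supported in $\{t/4\le|x|\le3/4\}$ and equal to $1$ on $\{t/2\le|x|\le1/2\}$. Apply (2.2) with $\tau=H$ and
$$
v=\psi u,\qquad G=(\tilde A-A)\nabla v+uA\nabla\psi,\qquad f=-b\cdot\nabla v+(A\nabla u+ub)\cdot\nabla\psi.
$$
The terms containing $\nabla v$ contribute at most $C_\kappa(1+H\epsilon)\|\nabla v\|$. They are absorbed by the left side, because $D_\kappa\le H\le\epsilon^{-2}/D_\kappa$ with $D_\kappa$ large. By the interior gradient estimate,
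$$
\|v\|\le C_\kappa\big[(4a_1/t)^HM(t)+(2a_1)^HM(1)\big].
$$
Put $a_2=8a_1^2$. The interior $L^\infty$ estimate on $\{s/2<|x|<2s\}$ and the maximum principle give
$$
M(s)\le C_\kappa\big[(a_2s/t)^HM(t)+(a_2s)^HM(1)\big],\qquad t\le s\le1/4.\tag{2.3}
$$

Set $a_0=e^2a_2$, and enlarge $D_\kappa$ so that $e^H\ge2C_\kappa$. Let $t\le1/a_0$. For $s=1/a_0$, the second term of (2.3) contributes at most $M(1/a_0)/2$. Hence
$$
M(1)\le e^HM(1/a_0)\le t^{-H}M(t).
$$
Inserting this in (2.3) with $s=2t$ gives $M(2t)\le2C_\kappa(2a_2)^HM(t)\le a_0^HM(t)$. ∎

**Lemma 5.** There is $C_1$ such that, if $\overline{B(x,r)}\subset B_2$, $r<1$, $1\le H\le r^{-\beta}$ and $0<M(x,r)\le e^H|u(x)|$, then
$$
\big|\{y\in B(x,r):|u(y)|\ge e^{-C_1H}|u(x)|\}\big|\ge r^n/C_1.
$$

*Proof.* Cubes are closed and axis-parallel, and $\ell(Q)$ denotes side length. Put $a=3a_0\sqrt n$ and
$$
\Gamma(Q)=\log\frac{M(aQ)}{M(Q)},
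$$
with $\Gamma(Q)=\infty$ if $M(Q)=0$. We only use cubes with $aQ\subset B(x,r)$ and $a\ell(Q)<1$.

*Step 1: subcubes.* There is $C_0\ge2$ such that, for every $\kappa\in(0,1)$, the following holds with some $D=D(\kappa)$:

$(*)$ If $\Gamma(Q)\le h$ and $D\le h\le\ell(Q)^{-\beta}/D$, then $\Gamma(Q')\le C_0h$ for every cube $Q'\subset Q$ with $\ell(Q')\ge\kappa\ell(Q)$.

Indeed, Lemma 4 applies to the ball of radius $a_0\sqrt n\,\ell(Q)$ concentric with $Q'$. In particular $M(Q')>0$. Double the ball inscribed in $Q'$ until it contains $aQ'$ or $Q$. The number of steps is bounded independently of $\kappa$. In the first case we are done. In the second, use also $M(aQ')\le M(aQ)\le e^hM(Q)$.

*Step 2: decay on average.* Choose integers $K$ and $j$ with
$$
\lfloor K/(3a)\rfloor>4C_0^2,\qquad(1-K^{-n})^j\le\frac1{4C_0},\qquad K^{j\beta}\ge C_0.
$$
Fix $\kappa=K^{-j}/a$, $D=D(\kappa)$ and $h_0=4C_0D$. Call $Q$ *admissible* if $M(Q)>0$ and $\Gamma(Q)\le\ell(Q)^{-\beta}/D$.

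Let $Q$ be admissible with $h=\Gamma(Q)\ge h_0$. Divide it into $K^n$ equal children, and continue for $j$ generations. By $(*)$, every cube $Q'$ of generation $j$ has $\Gamma(Q')\le C_0h$, so it is admissible. Chaining adjacent cubes also gives
$$
M(Q')\ge e^{-Ch}M(Q).\tag{2.4}
$$

Every cube $R$ of generation less than $j$ has a child with $\Gamma\le h/(4C_0)$. Suppose not, and start at a maximum point of $|u|$ on $a^{-1}R$. As long as we stay in $R$, we can multiply $|u|$ by at least $e^{h/(4C_0)}$ by moving at most $a\ell(R)/K$ in each coordinate. We can make $\lfloor K/(3a)\rfloor$ such moves inside $R$. This contradicts the bound $\Gamma(a^{-1}R)\le C_0h$ given by $(*)$.

Apply $(*)$ to these children. All but a proportion $(1-K^{-n})^j$ of the cubes of generation $j$ then have $\Gamma\le h/4$. The others have $\Gamma\le C_0h$. So the average of $\Gamma$ over generation $j$ is at most $h/2$.

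*Step 3: iteration.* Let $Q_0$ have centre $x$ and side $cr$. For small $c$ it is admissible, and $\Gamma(Q_0)\le H$. If $\Gamma(Q_i)\ge h_0$, choose $Q_{i+1}$ uniformly at random in generation $j$ of $Q_i$. Stop at the first index $k$ with $\Gamma(Q_k)<h_0$. By Step 2,
$$
\mathbb E\sum_{i<k}\Gamma(Q_i)\le2H.
$$
With probability at least $1/2$ this sum is at most $4H$, and then the process stops. By (2.4), stopping cubes with $M(Q_k)\ge e^{-CH}|u(x)|$ cover at least half of $Q_0$. Since $\Gamma(Q_k)<h_0$, the gradient estimate gives $|u|\ge M(Q_k)/2$ on a fixed proportion of each such cube. ∎

## 3. Two lemmas on collinear triples

We identify a ball with the pair $(x,r)$, and measure families of balls by
$$
d\sigma=r^{-2}\,dx\,dr.
$$
Lines $l=z+\mathbb R\theta$, with $\theta\in S^{n-1}$ and $z\in\theta^\perp$, carry the measure $dl=dz\,d\theta$. Given a Borel set $Y\subset\mathbb R^n\times\mathbb R^n$, call $(x,r)$ *$(Y,\eta)$-rich* if
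$$
|Y\cap(B(x,4r)\times B_{4r})|\ge\eta r^{2n}.
$$

**Lemma 6.** Suppose that each line $l$ contains a set $P_l$ of at most $q(l)$ points, where $q$ is measurable. Suppose that whenever $(y,h)\in Y$ and $y\pm h\in l$, both open segments $(y-h,y)$ and $(y,y+h)$ meet $P_l$. Then
$$
\sigma\{(Y,\eta)\text{-rich balls}\}\le\frac C\eta\int q(l)\,dl.
$$

*Proof.* By Fubini's theorem, the left side is at most
$$
\frac C\eta\iint_Y\int_{|h|/4}^\infty\frac{dr}{r^{n+2}}\,dy\,dh\le\frac C\eta\iint_Y\frac{dy\,dh}{|h|^{n+1}}.
$$
Write $h=t\theta$ and $y=z+s\theta$. The last integral becomes $\int\big(\iint\mathbf 1_Y\,t^{-2}ds\,dt\big)dl$.

Fix a line on which $P_l=\{p_1<\dots<p_k\}$ is finite. Only $s\in(p_1,p_k)$ contributes. If $s\in(p_i,p_{i+1})$, then $t\ge(p_{i+1}-p_i)/2$. So each gap contributes at most $2$ to the inner integral. ∎

Call $y-h,\ y,\ y+h$ an *alternating triple* for $v$ if $v(y-h)v(y)<0$ and $v(y)v(y+h)<0$.

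**Lemma 7.** There is $C_*=C_*(n,\Lambda)\ge2$ with the following property. Let $v\not\equiv0$ solve $\operatorname{div}(A_0\nabla v)=0$ in $B_4$, where $A_0$ is a constant symmetric matrix with $\Lambda^{-1}I\le A_0\le\Lambda I$. Suppose that $v$ has no alternating triple in $B_4$. Then $|v|+|\nabla v|>0$ on $B_3$, and
$$
\sup_{B(y,2t)}|v|\le C_*\sup_{B(y,t)}|v|\qquad\text{whenever }B(y,2t)\subset B_3.
$$

*Proof.* The function $v$ is analytic, so by the strong maximum principle it changes sign near each zero. If $v(y\pm h)>0$, the hypothesis gives $v\ge0$ near $y$, and hence $v(y)>0$. Thus $\{v>0\}$ is open and midpoint convex, so it is convex. The same holds for $\{v<0\}$.

If one of these sets is empty, Harnack's inequality proves the lemma. Otherwise a hyperplane separates them. Then $v=fg$, where $f$ is a nonconstant affine function, and $g$ is smooth and positive off $\{f=0\}$.

Apply the boundary Harnack inequality to $|v|$ and $|f|$ in half-balls of a fixed small radius centred on the hyperplane. Apply the ordinary Harnack inequality away from the hyperplane. Since $g$ is continuous across it, we obtain $0<\sup_{B_3}g\le C\inf_{B_3}g$. Both conclusions follow, because $\sup_{B(y,2t)}|f|\le2\sup_{B(y,t)}|f|$. ∎

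## 4. The main estimate

Normalise $M(0,1/2)=1$. Put
$$
m(x,r)=\log^+M(x,r),\qquad K_0=1+\log C_*.
$$
Call $B(y,t)$ *steep* if $\overline{B(y,2t)}\subset B_2$ and $m(y,2t)-m(y,t)>K_0$. For $x\in B_{1.9}$ define
$$
\rho(x)=\min\Big\{\frac1{100},\ \inf_{B(y,t)\text{ steep}}(|x-y|+t)\Big\},\qquad F(x)=m\big(x,\rho(x)/10\big),
$$
and set
$$
T(R)=\int_{B_R}\frac{dx}{\rho(x)}.
$$
The function $\rho$ is $1$-Lipschitz. It has a positive lower bound, depending on $u$, because $\log^+|u|$ is uniformly continuous on compact subsets of $B_2$. Hence $T(1.9)<\infty$. The function $F$ is continuous, vanishes on $B_{1/4}$, and satisfies $F\ge\log|u|$.

**Proposition 8.** $T(1.8)\le C(1+V)$.

The proof occupies the rest of this section.

### 4.1. Counting rich balls

No ball $B(x,t)$ with $t<\rho(x)$ is steep. If $|x-y|\le\rho(x)/20$, then $B(y,\rho(y)/10)\subset B(x,\rho(x)/5)$, and so $F(y)\le F(x)+K_0$. Moreover, $\int_{[x,y]}ds/\rho\le1/30$ implies $|x-y|\le\min(\rho(x),\rho(y))/20$. Subdividing a segment therefore gives
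$$
|F(x)-F(y)|\le K_0\Big(1+30\int_{[x,y]}\frac{ds}\rho\Big),\qquad x,y\in B_{1.9}.\tag{4.1}
$$

Among the pairs $(y,h)$ with $y\pm h\in B_{1.9}$, define
$$
\begin{aligned}
Y_{\rm sgn}&=\{(y,h):\ y-h,\,y,\,y+h\text{ is an alternating triple for }u\},\\
Y_\lambda&=\{(y,h):\ |F(y+h)-F(y)|>\lambda\text{ and }|F(y-h)-F(y)|>\lambda\}.
\end{aligned}
$$
For $R\le1.9$ and $\lambda\ge2K_0$ we have
$$
\sigma\{(x,r)\text{ is }(Y_{\rm sgn},\eta)\text{-rich},\ B(x,8r)\subset B_R\}\le CV/\eta,\tag{4.2}
$$
$$
\sigma\{(x,r)\text{ is }(Y_\lambda,\eta)\text{-rich},\ B(x,8r)\subset B_R\}\le CT(R)/(\eta\lambda).\tag{4.3}
$$
Both follow from Lemma 6, applied to the pairs with $y\pm h\in B_R$.

For (4.2), let $P_l$ be the set of zeros of $u$ on $l\cap B_R$. The integral-geometric inequality [Mat, Theorem 7.7] gives $\int\#P_l\,dl\le CV$.

For (4.3), note that by (4.1) each of the two segments has $\int ds/\rho>\lambda/(60K_0)$. Integrate $ds/\rho$ from one end of the chord $l\cap B_R$. Let $P_l$ consist of the points where this integral is a positive multiple of $\lambda/(60K_0)$. Then $\#P_l\le C\lambda^{-1}\int_{l\cap B_R}ds/\rho$, and integration over lines gives (4.3).

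### 4.2. Tame and wild balls

Put $p=\min(\beta,n)$, so that $p>n-3\ge0$. Let $\delta\in(0,1/2)$. We consider balls satisfying
$$
B(x,20r)\subset B_{1.9},\qquad\rho(x)<r.\tag{4.4}
$$
Such a ball contains a steep ball whose double lies in $B(x,2r)$. In particular $M(x,2r)>1$. Call $(x,r)$ *tame* if
$$
m(x,(t+\delta)r)-m(x,tr)\le\delta^{-p}\quad\text{for some }t\in[4,5],
$$
and *wild* otherwise.

**Lemma 9.** For each $\delta$ there are $r_\delta,\eta_\delta>0$ such that every tame ball satisfying (4.4) with $r<r_\delta$ is $(Y_{\rm sgn},\eta_\delta)$-rich.

*Proof.* Suppose not. Then there are equations satisfying (1.2), solutions $u_k$, and tame balls $(x_k,r_k)$ with $r_k\to0$ that are not $(Y_{\rm sgn},1/k)$-rich. Let $t_k\in[4,5]$ witness tameness, and set
$$
v_k(z)=\frac{u_k(x_k+r_kz)}{\sup_{B(x_k,t_kr_k)}|u_k|}.
$$
Then $\sup_{B_{t_k}}|v_k|=1$ and $\sup_{B_{t_k+\delta}}|v_k|\le\exp(\delta^{-p})$.

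Along a subsequence, $t_k\to t$ and $v_k\to v$ in $C^1_{\rm loc}(B_{t+\delta})$. The limit solves $\operatorname{div}(A_0\nabla v)=0$ with $A_0$ constant, and $\sup_{B_t}|v|=1$. By analyticity, $v\not\equiv0$ on $B_4$. An alternating triple for $v$ in $B_4$ would give a fixed open set of alternating triples for all $v_k$ with $k$ large. So there is none, and Lemma 7 applies to $v$.

By (4.4) there are balls $B(y_k,s_k)\subset B_1$ with
$$
\sup_{B(y_k,2s_k)}|v_k|>e^{K_0}\sup_{B(y_k,s_k)}|v_k|.
$$
We may assume that $y_k\to y$ and $s_k\to s$. If $s>0$, the ratio of the two suprema has limit at most $C_*$. If $s=0$, its upper limit is at most $2$, by $C^1$ convergence and $|v(y)|+|\nabla v(y)|>0$. Both cases contradict $e^{K_0}>C_*\ge2$. ∎

Put $\lambda_j=2^{j(p+1)}j^{-4}$.

**Lemma 10.** There are $c,\eta_*,\delta_0>0$, independent of $\delta$, with the following property. Let $\mathcal R_j$ be the family of $(Y_{\lambda_j},\eta_*)$-rich balls. If $\delta<\delta_0$ and $(x,r)$ is wild and satisfies (4.4), then for some $j$ with $2^{-j}<\delta$,
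$$
\sigma\{(z,t)\in\mathcal R_j:\ |z-x|<6r,\ 2^{-j}r\le t\le r\}\ge c\,j^{-3}2^{-j(n-2)}r^{n-1}.\tag{4.5}
$$

*Proof.* Rescale $B(x,r)$ to $B_1$, and rescale $\rho$ as a length. In these units, Lemma 5 applies to a ball of radius $s<1$ whenever $1\le H\le s^{-p}$. Put $g(t)=\log M(0,t)$.

*Step 1: many distinct levels.* Set $t_0=4$. As long as $t_i\le5$, wildness and continuity give $s_i\in(0,\delta)$ with
$$
g(t_i+s_i)-g(t_i)=s_i^{-p}.
$$
Put $t_{i+1}=t_i+s_i$. Each step increases $g$ by at least $1$, so the process ends, and $\sum s_i\ge1$. By pigeonholing, there is $s=2^{-j}<\delta$ such that the set $I=\{i:s\le s_i<2s\}$ has cardinality
$$
k\ge\frac1{4sj^2}.\tag{4.6}
$$
For $i\in I$, the radii $t_i$ are $s$-separated and the values $g(t_i)$ are $(2s)^{-p}$-separated.

Choose $x_i\in\partial B_{t_i}$ with $\log|u(x_i)|=g(t_i)$. Lemma 5 with $H=s^{-p}$ gives sets $E_i\subset B(x_i,s/2)$ with $|E_i|\ge\theta s^n$ on which $F\ge g(t_i)-C_1s^{-p}$. Here $\theta>0$ is a constant, and we take $\theta\le2^{-n-2}|B_1|$.

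For $y\in E_i$ we have $\rho(y)<7$. Doubling at most $j+1$ balls that are not steep gives
$$
F(y)\le m(y,s/2)+K_0(j+1)\le g(t_i)+Cs^{-p}.
$$
Hence
$$
|F-g(t_i)|\le Cs^{-p}\quad\text{on }E_i.\tag{4.7}
$$

*Step 2: spreading a level.* Let $\varrho$ be one of the $j$ scales $s,2s,\dots,1/2$. Say that $i\in I$ is *blocked at* $\varrho$ if
$$
|Y_{\lambda_j}\cap(B(x_i,\varrho)\times B_\varrho)|\ge\tfrac12\theta|B_1|\varrho^{2n}.
$$
Suppose that $i$ is not blocked at $\varrho$, and let $E\subset B(x_i,\varrho)$ have $|E|\ge\theta\varrho^n$. Then there is $y\in E$ such that $(y,h)\notin Y_{\lambda_j}$ for at least half of the $h\in B_\varrho$. For each such $h$, one of the points $y\pm h$ belongs to
$$
E'=\{y'\in B(y,\varrho):|F(y')-F(y)|\le\lambda_j\}.
$$
Thus $E'\subset B(x_i,2\varrho)$ and $|E'|\ge|B_\varrho|/4\ge\theta(2\varrho)^n$.

If $i$ is never blocked, repeat this $j$ times, starting from $E_i$. By (4.7), we obtain a subset of $B_6$ of measure at least $\theta$ on which
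$$
|F-g(t_i)|\le Cs^{-p}+j\lambda_j.
$$
Suppose that at least $k/2$ indices are never blocked. Then some point of $B_6$ lies in at least $ck$ of these subsets. The separation of the values $g(t_i)$ gives
$$
k\le C(1+s^pj\lambda_j)=C(1+s^{-1}j^{-3}).
$$
This contradicts (4.6) when $\delta_0$ is small, since $j$ is then large.

*Step 3: counting.* It follows that at least $k/(2j)$ indices are blocked at a common scale $\varrho$. For each such $i$, every ball $(z,t)$ with $z\in B(x_i,\varrho)$ and $\varrho\le t\le2\varrho$ belongs to $\mathcal R_j$, if we take $\eta_*=2^{-2n-1}\theta|B_1|$.

The radii $|x_i|$ are $s$-separated, so the balls $B(x_i,\varrho)$ overlap at most $C\varrho/s$ times. The $\sigma$-measure of these rich balls is therefore at least
$$
c\,\frac kj\cdot\frac s\varrho\cdot\varrho^n\cdot\frac1\varrho\ge cj^{-3}\varrho^{n-2}\ge cj^{-3}s^{n-2}.
$$
Scaling back multiplies $\sigma$ by $r^{n-1}$. ∎

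### 4.3. Proof of Proposition 8

Let $1.8\le R<R'\le1.9$. Since $\int_\rho^\infty r^{-2}dr=1/\rho$,
$$
T(R)=\sigma\{(x,r):x\in B_R,\ r>\rho(x)\}.\tag{4.8}
$$
Let $\mathcal W$ be the family of wild balls in (4.8) with $r<(R'-R)/20$. For these balls, all the pairs $(z,t)$ in (4.5) satisfy $B(z,8t)\subset B_{R'}$. For fixed $(z,t)$,
$$
\int_{\{|x-z|<6r,\ t\le r\le2^jt\}}r^{1-n}\,d\sigma(x,r)\le Cj.
$$
Divide (4.5) by its right side, sum over $j$, and integrate over $\mathcal W$. For small $\delta$ we have $\lambda_j\ge2K_0$, so (4.3) gives
$$
\sigma(\mathcal W)\le C\sum_{2^{-j}<\delta}j^42^{j(n-2)}\frac{T(R')}{\lambda_j}=CT(R')\sum_{2^{-j}<\delta}j^82^{-j(p-n+3)}.
$$
The series converges because $p>n-3$, and $C$ does not depend on $\delta$. Fix $\delta=\delta(n,\alpha,\Lambda)$ so small that $\sigma(\mathcal W)\le T(R')/4$.

By Lemma 9 and (4.2), the tame balls with $r<\min(r_\delta,(R'-R)/20)$ contribute at most $CV$ to (4.8). The balls of larger radius contribute at most $C/(R'-R)$. Hence
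$$
T(R)\le\tfrac14T(R')+CV+\frac C{R'-R}.
$$
Iterate this with $R_i=1.9-2^{-i}/10$. Since $T(1.9)<\infty$, we obtain
$$
T(1.8)\le C\sum_{i\ge0}4^{-i}(V+2^i)\le C(1+V).\qquad∎
$$

## 5. Proofs of Theorem 1 and Corollary 3

**Proof of (1.3).** We may assume that $N$ is large. Average (4.1) over $y\in B_{1/4}$, where $F=0$, using polar coordinates at $x$. This gives
$$
F(x)\le C+C\int_{B_{1.8}}\frac{dz}{\rho(z)|x-z|^{n-1}},\qquad x\in B_{1.8}.\tag{5.1}
$$

Let $g(t)=\log M(0,t)$, so that $g(1)=N\log2$. Put $d=(n-1)/\gamma$. Choose $t_*\in[1,3/2)$ maximising $(3/2-t)^dg(t)$, and set $G=g(t_*)$ and $\ell=(3/2-t_*)/2$. Then
$$
G\ge N\log2,\qquad G\ell^d\ge cN,\qquad g(t_*+\ell)\le2^dG.
$$
For a large constant $k_0$, define
$$
k=\lceil k_0G^{1/(1+\beta)}\rceil,\qquad s=\ell/k,\qquad t_i=t_*+is,\qquad H=2^{d+1}G/k.
$$
We fix $k_0$ so that $C_1H\le G/2$ and $H\le k^\beta\le s^{-\beta}$. Since $N$ is large, we also have $H\ge1$.

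At least $k/2$ of the indices $0\le i<k$ satisfy $g(t_{i+1})-g(t_i)\le H$. For each of them, choose a maximum point $x_i$ of $|u|$ on $\partial B_{t_i}$. By Lemma 5, $F\ge G/2$ on a subset of $B(x_i,s)$ of measure at least $cs^n$. Average (5.1) over this subset. Since $G$ is large,
$$
G\le C\int_{B_{1.8}}\frac{dz}{\rho(z)(s+|x_i-z|)^{n-1}}.
$$
As $n\ge3$, for every $z$ we have
$$
\sum_i(s+|x_i-z|)^{1-n}\le\sum_i\big(s+\big|t_i-|z|\big|\big)^{1-n}\le Cs^{1-n}.
$$
Summing over $i$ therefore gives
$$
CT(1.8)\ge kGs^{n-1}=G\ell^{n-1}k^{2-n}\ge cG^\gamma\ell^{n-1}=c(G\ell^d)^\gamma\ge cN^\gamma.
$$
Proposition 8 now yields (1.3). ∎

**Proof of (1.4).** By (1.3), it suffices to show that $V\ge c$ when $u(0)=0$. Suppose instead that there are solutions with $u_k(0)=0$, $\sup_{B_{1/2}}|u_k|=1$ and $V(u_k)\to0$. By (1.3), the $u_k$ are uniformly bounded on $B_1$.

Along a subsequence, $A_k$ converges uniformly, $b_k$ converges weak-$*$, and $u_k\to u$ in $C^1_{\rm loc}(B_1)$. The limit is a nonzero solution in $B_1$ with $u(0)=0$. By the strong maximum principle it takes both signs.

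So there are two fixed balls of equal radius such that, for large $k$, the function $u_k$ is positive on one and negative on the other. Project the nodal set of $u_k$ along the line joining their centres. The image contains a fixed $(n-1)$-dimensional ball, which contradicts $V(u_k)\to0$. ∎

If $u\equiv0$ on $B_{1/2}$, then $V=\infty$. So $V\ge c$ holds for every solution with $u(0)=0$.

**Proof of Corollary 3.** A ball on which $\varphi$ has no zero has first Dirichlet eigenvalue at least $\lambda$. Hence its radius is at most $C\lambda^{-1/2}$. For a small constant $c_0$, we can therefore find $c\lambda^{n/2}$ disjoint coordinate balls of radius $3c_0\lambda^{-1/2}$ centred at zeros of $\varphi$.

Rescale one of them to $B_3$. The equation becomes $\operatorname{div}(A\nabla\varphi)+q\varphi=0$, with $A$ as in (1.2) and $|q|\le Cc_0^2$. For small $c_0$, the solution $f$ of this equation with boundary value $1$ satisfies $1/2\le f\le2$, and it is bounded in $C^1(B_2)$.

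The quotient $u=\varphi/f$ solves $\operatorname{div}(f^2A\nabla u)=0$ and vanishes at $0$. By Theorem 1, each ball contributes at least $c\lambda^{-(n-1)/2}$ to the nodal volume. Summing proves the claim. ∎

## 6. Proof of Theorem 2

We construct a solution $v$ that grows like $e^{kt}$ along an axis and is tiny outside a thin tube. Then we take $u=v-v(0)$. The notation of this section is independent of Sections 2–5.

Write $x=(t,r\theta)$ with $t\in\mathbb R$, $r\ge0$ and $\theta\in S^{n-2}$. Let $\Delta_S$ be the Laplacian in $\theta$. Let $\Pi$ be the orthogonal projection onto the tangent space of the sphere on which $t$ and $r$ are constant. For a function $a=a(r)$ equal to $1$ near $r=0$, put
$$
L_a=\Delta+(a-1)r^{-2}\Delta_S=\operatorname{div}\big((I+(a-1)\Pi)\nabla\,\cdot\big).
$$

### Step 1: parameters

Fix a small $\eta>0$. All asymptotics refer to $\delta\to0$, and constants do not depend on $\delta$ or $j$. Put
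$$
\tau=\delta^\alpha,\qquad w=\delta^{1-\alpha},\qquad k=\delta^{-1-\alpha-\eta},
$$
$$
\omega_j=k\sinh(j\tau),\qquad\zeta_j=k+i\omega_j,\qquad k_j=|\zeta_j|=k\cosh(j\tau).
$$
Let $J$ be the first index with $\omega_J\ge k/w$. Then $k_J\le Ck/w$ and $J\tau\le C\log(1/\delta)$.

Set $r_j=w+10j\delta$ for $1\le j\le J$, with $r_0=-\infty$ and $r_{J+1}=\infty$. Let $\phi(r)$ be the continuous function that vanishes for $r\le r_1$ and has slope $-\omega_j$ on $(r_j,r_{j+1})$.

For $1\le j\le J$, put $d_j=(\omega_j-\omega_{j-1})\delta$ and $\xi_j=(r-r_j)/\delta$. Then
$$
\delta^{-\eta}\le d_j\le\tau\delta k_j\le Ck\tau^2.\tag{6.1}
$$
On $|\xi_j|\le5$ define
$$
\psi_j=\phi+d_j\big(3-\xi_j^2+|\xi_j|/2\big).
$$
The corners at $r_j$ cancel, so $\psi_j$ is a quadratic polynomial in $r$. It satisfies
$$
\psi_j'=-\omega_j+O(\tau k_j),\qquad\psi_j''=O(\tau k_j/\delta).\tag{6.2}
$$
Define the amplitudes $\Phi=r^{1-n/2}e^{kt+\phi}$ and $\Psi_j=r^{1-n/2}e^{kt+\psi_j}$. By (6.1),
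$$
\Phi\le e^{-\delta^{-\eta}}\Psi_j\ \text{ for }|\xi_j|\le1,\qquad\Psi_j\le e^{-\delta^{-\eta}}\Phi\ \text{ for }3\le|\xi_j|\le4.\tag{6.3}
$$
We call the regions in (6.3) the *switching zones*.

### Step 2: axisymmetric modes

Let $\nu=(n-3)/2$. For $0\le j\le J$ put
$$
U_j=c_j\operatorname{Re}\big[e^{\zeta_jt}(\zeta_jr)^{-\nu}H^{(1)}_\nu(\zeta_jr)\big],\qquad c_j>0,
$$
where $H^{(1)}_\nu$ is the Hankel function. By Bessel's equation, $U_j$ is harmonic for $r>0$. It does not depend on $\theta$, so $L_aU_j=0$ for every $a$.

We use the classical expansion $H^{(1)}_\nu(z)=\text{const}\cdot z^{-1/2}e^{iz}(1+O(1/|z|))$. It holds uniformly for $0\le\arg z\le\pi/2$ and may be differentiated. Since $kw\to\infty$, we can choose $c_j$ so that $c_j$ times the bracket has modulus $(1+o(1))\Phi$ on $\{r\ge w,\ r_j\le r\le r_{j+1}\}$. The logarithmic derivatives of the bracket in $t$ and $r$ are $\zeta_j$ and $i\zeta_j(1+o(1))$. So, on this set,
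$$
|\nabla U_j|\ge ck_j\Phi,\qquad|D^mU_j|\le Ck_j^m\Phi\quad(0\le m\le4).\tag{6.4}
$$

The first mode is $U_0=c_0e^{kt}f(kr)$, where $f(s)=s^{-\nu}J_\nu(s)$ and $J_\nu$ is the Bessel function. It is harmonic across the axis, and $c_0\asymp k^{(n-2)/2}$. We have $f(0)>0$ and
$$
(f^2+f'^2)'=-2(n-2)f'^2/s.
$$
Hence $|f|\le f(0)$. Also, $f^2+f'^2$ is positive and varies by a bounded factor on unit intervals. Interior estimates give
$$
|D^4U_0|\le Ck^3|\nabla U_0|\quad\text{and}\quad\nabla U_0\ne0\quad\text{everywhere}.\tag{6.5}
$$

### Step 3: angular modes

For $1\le j\le J$, let $Z_j$ be the zonal spherical harmonic on $S^{n-2}$ of degree $l_j=\lceil k_jr_j\rceil$, equal to $1$ at its pole. For $n=3$ this is $\cos(l_j\vartheta)$. Its eigenvalue is $\mu_j=l_j(l_j+n-3)$.

Put $e_j=(Z_j^2+|\nabla_SZ_j|^2/\mu_j)^{1/2}$. In the polar angle $\vartheta$, the equation for $Z_j$ gives
$$
(e_j^2)'=-2(n-3)\cot\vartheta\,(Z_j')^2/\mu_j.
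$$
Therefore $e_j\le1$, and so $e_j\ge1/2$ within distance $c/l_j$ of the poles. Also $|(\log e_j)'|\le(n-3)|\cot\vartheta|$. It follows that $e_j\ge cl_j^{3-n}\ge\delta^C$, and that $e_j$ varies by a bounded factor on balls of radius $1/l_j$. Interior estimates give $|\nabla_S^mZ_j|\le Cl_j^me_j$ for $m\le4$.

Set $W_j=\Psi_jZ_j$ on $|\xi_j|\le5$. There $l_j/r\asymp k_j$, and $|\nabla\log\Psi_j|\asymp k_j$ by (6.2). Hence
$$
|\nabla W_j|\ge ck_j\Psi_je_j,\qquad|D^mW_j|\le Ck_j^m\Psi_je_j\quad(0\le m\le4).\tag{6.6}
$$
A direct computation shows that $L_{a_j}W_j=0$, where
$$
a_j(r)=\frac1{\mu_j}\Big[r^2\big(k^2+(\psi_j')^2+\psi_j''\big)-\frac{(n-2)(n-4)}4\Big].
$$
We have $r/r_j=1+O(\tau)$, $\mu_j=k_j^2r_j^2(1+O(\tau))$, $k_j\delta\ge1$ and $1/r\le\tau/\delta$. With (6.2), these give
$$
|a_j-1|\le C\tau,\qquad|a_j'|\le C\tau/\delta.
$$
Cut off each $a_j-1$ in $4<|\xi_j|<5$. This produces a smooth function $a$ with the same two bounds. It equals $a_j$ on $|\xi_j|\le4$ for every $j$, and equals $1$ outside the layers $|\xi_j|<5$.

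The matrix $(a-1)\Pi$ is bounded by $C\tau$, and its gradient is bounded by $C\tau/\delta$. Its $C^\alpha$ seminorm is therefore at most $C\tau\delta^{-\alpha}=C$.

### Step 4: gluing

Take smooth cutoffs in $r$, with values in $[0,1]$ and $m$-th derivatives $O(\delta^{-m})$, as follows:

- $\chi_j$ is supported in $(r_j,r_{j+1})$ and equals $1$ on $[r_j+\delta,r_{j+1}-\delta]$;
- $\tilde\chi_j$ is supported in $|\xi_j|<4$ and equals $1$ on $|\xi_j|\le3$.

Define
$$
v=\sum_{j=0}^J\chi_jU_j+\sum_{j=1}^J\tilde\chi_jW_j,\qquad X=-\Big(\int_{-\infty}^tL_av\,dt'\Big)\mathbf e_t,
$$
where $\mathbf e_t$ is the unit vector along the axis. The integral converges because all amplitudes are proportional to $e^{kt}$. The field $X$ is smooth and supported in the switching zones, and $\operatorname{div}X=-L_av$.

In each switching zone one mode is not cut off, and it solves $L_a(\cdot)=0$. By (6.3), (6.4) and (6.6), the remaining terms and their derivatives up to order four are at most $\delta^{-C}e^{-\delta^{-\eta}}$ times the length of the gradient of that mode. Thus, in the zones,
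$$
\nabla v\ne0,\qquad|D^2v|\le\delta^{-C}|\nabla v|,\qquad|X|+|DX|\le\delta^{-C}e^{-\delta^{-\eta}}|\nabla v|.
$$
In the zones set
$$
E=\frac{X\otimes\nabla v+\nabla v\otimes X}{|\nabla v|^2}-\frac{(X\cdot\nabla v)\,\nabla v\otimes\nabla v}{|\nabla v|^4},
$$
and set $E=0$ elsewhere. This matrix is smooth and symmetric, $E\nabla v=X$, and $\|E\|_{C^1}\to0$. Therefore
$$
A=I+(a-1)\Pi+E
$$
satisfies (1.2) with $\Lambda$ independent of $\delta$. The function $u=v-v(0)$ solves $\operatorname{div}(A\nabla u)=0$ and vanishes at $0$.

### Step 5: growth and location of the zeros

We have $1\le v(0)\le\delta^{-C}$, and $v=v(0)e^{kt}$ on the axis. By (6.1) and $\phi\le0$, we have $|v|\le e^{kt+o(k)}$ everywhere. Hence $\log\sup_{B_R}|u|=kR+o(k)$ for $R=1/2$ and $R=1$, so
$$
N(u)\asymp k.
$$
In $B_2\cap\{r\ge r_J+3w\}$ we have $|v|\le\delta^{-C}e^{2k-3w\omega_J}<1$. So the zeros of $u$ in $B_2$ lie in the tube
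$$
r\le r_J+3w\le Cw\log(1/\delta).\tag{6.7}
$$

### Step 6: the nodal volume

For $K>0$ write $S_K=\sum_{m=1}^3K^{-m}|D^mu|$. We claim that, with $K=k_J$,
$$
S_K>0\quad\text{and}\quad K^{-4}|D^4u|\le CS_K\quad\text{everywhere}.\tag{6.8}
$$
This property persists when $K$ increases. So it suffices to check it at each point with $K$ equal to the local frequency $k_j$.

Where only one mode is present, and in the switching zones, it follows from (6.3)–(6.6). At the remaining points, $v=U_i+W_j$ with $i\in\{j-1,j\}$. There $W_j=-\mu_j^{-1}\Delta_Su$. Since $\mu_j\asymp k_j^2r^2$ and $k_jr\ge1$, this gives $|\nabla W_j|\le Ck_jS_{k_j}$. The same bound then holds for $\nabla U_i=\nabla u-\nabla W_j$. By (6.4) and (6.6),
$$
k_j^{-4}|D^4u|\le C(\Phi+\Psi_je_j)\le CS_{k_j}.
$$
This proves (6.8).

Rescale so that $K=1$, and fix a point $x_0$. By (6.8), $|\nabla S_1|\le CS_1$ almost everywhere. Hence $|D^mu|\le CS_1(x_0)$ on $B(x_0,1)$ for $1\le m\le4$.

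For some $m\in\{1,2,3\}$ we have $|D^mu(x_0)|\ge S_1(x_0)/3$. Near a direction maximising the absolute value of the $m$-th directional derivative, choose unit vectors $\mathbf v_1,\dots,\mathbf v_n$ with
$$
|\det(\mathbf v_1,\dots,\mathbf v_n)|\ge c,\qquad|\partial_{\mathbf v_i}^mu(x_0)|\ge cS_1(x_0).
$$
These derivatives do not vanish on a ball $B(x_0,c')$ of fixed radius. By Rolle's theorem, each line parallel to some $\mathbf v_i$ contains at most three zeros of $u$ in this ball.

The zero set is countably $(n-1)$-rectifiable, since $u$ is smooth and vanishes to finite order. The area formula, applied to the projections along the $\mathbf v_i$, bounds its measure in $B(x_0,c')$ by $C$.

In the original units, every ball of radius $c'/k_J$ thus contains nodal volume at most $Ck_J^{1-n}$. The part of the tube (6.7) in $B_2$ is covered by $C(w\log(1/\delta))^{n-1}k_J^n$ such balls. Since $k_J\le Ck/w$,
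$$
V(u)\le Ckw^{n-2}\log^{n-1}(1/\delta)\le Ck^{\,1-(n-2)\frac{1-\alpha}{1+\alpha+\eta}}\log^{n-1}k.
$$
Choose $\eta$ so that the exponent is less than $\gamma+\varepsilon$, and let $\delta\to0$. Since $N(u)\asymp k$, Theorem 2 follows. ∎
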